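# The probabilistic degree of OR, and of every symmetric function, over the reals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Real probabilistic polynomials of degree $O(\log n)$ for the $n$-bit OR have been known since 1991, while the best lower bound has been $(\log n)^{1/2-o(1)}$. We prove that the answer is $\Theta(\log n)$. More generally, we determine up to absolute constants the real probabilistic degree of every symmetric Boolean function, at every error rate. We also show that every function depending on $n$ variables has probabilistic degree $\Omega(\sqrt{\log n})$, which is optimal. The upper bound for symmetric functions uses the recursive subsampling of Alman and Williams, and the lower bounds use a new restriction theorem for supports of real polynomials.

## 1. Introduction

An *$\varepsilon$-error probabilistic polynomial* for $f:\{0,1\}^n\to\{0,1\}$ is a finitely supported random real polynomial $\mathbf P$ with $\Pr[\mathbf P(x)\ne f(x)]\le\varepsilon$ for every $x$. The *probabilistic degree* $\operatorname{pdeg}_\varepsilon(f)$ is the least $d$ such that some such $\mathbf P$ always has degree at most $d$. We write $\operatorname{pdeg}=\operatorname{pdeg}_{1/3}$, and throughout
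$$k=\ln(1/\varepsilon).$$

Agreement of a polynomial with $f$ on a given set is a rational linear system in its coefficients. So $\operatorname{pdeg}_\varepsilon(f)$ is the same over all fields of characteristic zero.

### Previous results

**OR.** Over a fixed finite field, OR has probabilistic degree $O(k)$ [Raz87]. Over the reals, Beigel, Reingold and Spielman [BRS91] and Tarui [Tar93] proved the upper bound $O(k\log n)$, on which the real probabilistic polynomials for $\mathsf{AC}^0$ are built. Bhandari, Harsha, Molli and Srinivasan [BHMS18] refined it to $O(k\log(2n/k))$.

For constant error, Meka, Nguyen and Vu [MNV16] proved the lower bound $\widetilde\Omega(\log\log n)$. Harsha and Srinivasan [HS19] improved this to
$$\Omega\!\left(\sqrt{\log n}\,/(\log\log n)^{3/2}\right),$$
which to our knowledge is the best previous bound. Nearly tight bounds were known only when $1-\mathbf P$ is a product of affine forms [BHMS18]. That paper asks for the true dependence on $n$, and whether the dependence on $n$ and $\varepsilon$ is additive or multiplicative.

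The known lower bounds use polynomial Littlewood–Offord inequalities. These necessarily need $2^{\Omega(d)}$ disjoint monomials of degree $d$, even in their recent optimal form [Gre26]. The argument of [HS19] therefore spends $\Omega(d)$ dyadic scales of Hamming weight per unit of degree, and stops at $\sqrt{\log n}$.

**Symmetric functions.** Alman and Williams [AW15] proved $\operatorname{pdeg}_\varepsilon(f)=O(\sqrt{nk})$ for every symmetric $f$. Srinivasan, Tripathi and Venkitesh [STV19] determined the probabilistic degree of each symmetric function up to $\operatorname{polylog}(n)$ factors, and asked to remove these factors. Srinivasan [Sri23] did so in fixed positive characteristic. Characteristic zero was left open, with OR identified as the obstacle.

**Arbitrary functions.** Srinivasan and Venkitesh [SV21] showed that the least probabilistic degree of a function depending on all $n$ variables lies between $(\log n)^{1/3-o(1)}$ and $O(\sqrt{\log n})$.

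### New results

We settle all three questions. All implied constants are absolute.

**Theorem 1.** For $2^{-n}\le\varepsilon\le1/3$,
$$\operatorname{pdeg}_\varepsilon(\mathrm{OR}_n)=\Theta\big(k\log(2n/k)\big).$$
In particular, $\operatorname{pdeg}(\mathrm{OR}_n)=\Theta(\log n)$.

**Theorem 2.** Let $f$ be a nonconstant symmetric function of $n$ bits. Let $t$ be the least nonnegative integer such that $f$ is constant on the Hamming weights in $[t,n-t]$, a range that may be empty. For $2^{-n}\le\varepsilon\le1/3$,
$$\operatorname{pdeg}_\varepsilon(f)=\Theta\big(\sqrt{tk}+k\log(2n/k)\big).$$

**Theorem 3.** Every nonconstant Boolean function satisfies $\operatorname{pdeg}(f)=\Omega(\log D(f))$, where $D(f)$ is its decision tree depth. If $f$ depends on $n$ variables, then $\operatorname{pdeg}(f)=\Omega(\sqrt{\log n})$.

The main step is an inequality for a single polynomial. Let $\mu_\tau$ be the product measure on $\{0,1\}^n$ in which each bit is $1$ with probability $\tau$, and let $\mu=\mu_{1/2}$.

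**Theorem 4.** If $P$ is a real polynomial with $P(0)\neq0$, then
$$\int_0^{1/2}\ln\frac1{\Pr_{x\sim\mu_\tau}[P(x)\ne0]}\;\frac{d\tau}{\tau}\;\le\;600\deg P .$$

This in turn uses a restriction theorem. A set is *$p$-random* if it contains each element independently with probability $p$.

**Theorem 5.** Let $P$ be a real polynomial of degree at most $d$, and let $0<p\le1$. Leave a $p$-random set of variables free, and fix the others to uniformly random bits. Then
$$\Pr[\text{the restricted function is not identically zero}]\;\le\;e^{4dp^{1/3}}\Pr_{x\sim\mu}[P(x)\neq0].$$

Theorem 5 fails over $\mathbb F_2$, as a product of $d$ long parities on disjoint blocks shows.

### Method and credit

Alman and Williams [AW15] let a random subsample locate the input within a short window, and pay degree only for that window. They then recurse with summable losses, so that no logarithmic factor appears. We use this construction directly for the upper bound in Theorem 2.

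For Theorem 4 we work with an unknown polynomial. A sparse subsample accounts for part of the degree. We remove that part by extracting a coefficient, which leaves only the degree that belongs to a short window of scales. We then recurse on the window, again with summable losses. Theorem 5 controls the error of a step, as Hoeffding's inequality does in [AW15].

Several other ideas are borrowed.

- Tracking degree under restrictions across many scales comes from [RV13, MNV16, HS19].
- Lemma 6 is a leading-monomial argument in the tradition of [Smo93, NW15].
- Lemma 7 compares a Frobenius norm with a dimension count along the degree filtration. It is inspired by the recent work on the Gotsman–Linial and Littlewood–Offord problems [OAI26, Gre26].
- The second half of Section 7 follows the projection argument of [SV21].

## 2. Preliminaries

We identify functions on the cube with multilinear polynomials, and write $x^S=\prod_{i\in S}x_i$ and $|x|=\sum_i x_i$. Let $V_j$ be the space of functions of degree at most $j$, with $V_{-1}=\{0\}$.

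Put $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$ and $\hat f(S)=\mathbb E_\mu[f\chi_S]$, and define
$$\operatorname{Stab}_\theta(f)=\sum_S\theta^{|S|}\hat f(S)^2 .$$

Besides Chernoff–Hoeffding bounds, we use four standard facts.

- **(F1)** A nonzero $P\in V_d$ satisfies $\Pr_\mu[P\ne0]\ge2^{-d}$.
- **(F2)** For $\delta\le1/3$, $\operatorname{pdeg}_\delta(f)=O(\operatorname{pdeg}(f)\log(1/\delta))$ [HS19, Theorem 1].
- **(F3)** For $j\le\min(w,N-w)$, the inclusion matrix of $j$-subsets versus $w$-subsets of $[N]$ has real rank $\binom Nj$ [Got66].
- **(F4)** $D(f)\le \operatorname{bs}(f)^3$ [BBCMW01]. Here $\operatorname{bs}(f)$ is the largest $s$ for which there are an input and $s$ disjoint blocks of variables such that flipping any one block changes $f$.

## 3. The restriction theorem

Fix a nonzero $P\in V_d$ and let $U=\{x:P(x)\ne0\}$. Let $h(j)$ be the dimension of the restriction of $V_j$ to $U$.

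**Lemma 6.** For $0<\lambda<1$,
$$(1-\lambda)\sum_{j\ge0}h(j)\lambda^j\le\lambda^{-d}(1+\lambda)^n\mu(U).$$

*Proof.* Order the monomials $x^S$ first by $|S|$ and then by $\sum_{i\in S}2^i$. Let $I$ be the space of functions supported on $U$. Let $\mathcal L$ be the family of sets $S$ such that $x^S$ is the largest monomial of some nonzero member of $I$. By Gaussian elimination,
$$|\mathcal L|=|U|,\qquad \dim(I\cap V_j)=\#\{S\in\mathcal L:|S|\le j\}.$$

If $Q\in I$ has largest monomial $x^S$ and $i\notin S$, then $x_iQ\in I$ has largest monomial $x^{S\cup\{i\}}$. So $\mathcal L$ is closed upwards, and $\mu_\tau(\mathcal L)\le\mu(\mathcal L)=\mu(U)$ for $\tau\le1/2$.

Multiplication by $P$ maps $V_j$ into $I\cap V_{j+d}$, and its kernel consists of the functions vanishing on $U$. Hence $h(j)\le\#\{S\in\mathcal L:|S|\le j+d\}$. Summing over $j$,
$$(1-\lambda)\sum_{j\ge0}h(j)\lambda^j\le\sum_{S\in\mathcal L}\lambda^{|S|-d}=\lambda^{-d}(1+\lambda)^n\,\mu_{\lambda/(1+\lambda)}(\mathcal L).$$
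Since $\lambda/(1+\lambda)<1/2$, the lemma follows. ∎

The next lemma says that a distribution on $U$, after a little noise, cannot spread over a set much larger than $U$.

**Lemma 7.** Let $\eta>0$ and $\theta=1/\cosh\eta$. Every function $f\ge0$ supported on $U$ satisfies
$$(\mathbb Ef)^2\le e^{2\eta d}\,\mu(U)\operatorname{Stab}_\theta(f).$$

*Proof.* Assume $f\neq0$. Put $\rho=e^{-\eta}$, so that $\theta=2\rho/(1+\rho^2)$. Give the functions on $\operatorname{supp}f$ the inner product $\langle g,g'\rangle_f=\mathbb E[fgg']$.

Build an orthonormal basis $(\varphi_\alpha)$ by extending bases of the restrictions of $V_0,V_1,\dots,V_n$ in turn. Let $j_\alpha$ be the stage at which $\varphi_\alpha$ is added. Then $\langle\chi_S,\varphi_\alpha\rangle_f=0$ whenever $|S|<j_\alpha$. At most $h(j)$ indices have $j_\alpha\le j$, so Lemma 6 with $\lambda=\rho^2$ gives
$$\sum_\alpha\rho^{2j_\alpha}\le\rho^{-2d}(1+\rho^2)^n\mu(U).\tag{1}$$

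Define vectors indexed by subsets of $[n]$ by $v_\alpha(S)=\rho^{|S|/2}\langle\chi_S,\varphi_\alpha\rangle_f$, and let $X=\sum_\alpha v_\alpha v_\alpha^{\mathsf T}$. By Parseval's identity,
$$X_{S,S'}=\rho^{(|S|+|S'|)/2}\,\hat f(S\triangle S').$$
Therefore
$$\begin{aligned}\sum_\alpha\|v_\alpha\|^4&\le\sum_{\alpha,\alpha'}\langle v_\alpha,v_{\alpha'}\rangle^2=\sum_{S,S'}X_{S,S'}^2\\&=\sum_A\hat f(A)^2(2\rho)^{|A|}(1+\rho^2)^{n-|A|}=(1+\rho^2)^n\operatorname{Stab}_\theta(f).\end{aligned}\tag{2}$$

Since $v_\alpha(S)=0$ for $|S|<j_\alpha$, we also have
$$(1+\rho^2)^n\,\mathbb Ef=\sum_S\rho^{|S|}X_{S,S}=\sum_\alpha\sum_S\rho^{|S|}v_\alpha(S)^2\le\sum_\alpha\rho^{j_\alpha}\|v_\alpha\|^2 .$$
Square this, apply Cauchy–Schwarz with (1) and (2), and cancel $(1+\rho^2)^{2n}$. ∎

**Proof of Theorem 5.** The case $P=0$ is trivial. For $R\subseteq[n]$ and a point $x$, let $P_{R,x}$ be the polynomial in the variables of $R$ obtained by fixing the others as in $x$. Let $U_R=\{x:P_{R,x}\not\equiv0\}$. We must bound $m=\mathbb E_R\,\mu(U_R)$ for $p$-random $R$. We move the mass of $U_R$ onto $U$, and show that noise hides the move.

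*Step 1: moving the mass.* For $x\in U_R$, let $T=T(R,x)\subseteq R$ index the lexicographically first monomial of maximum degree in $P_{R,x}$. Then $|T|\le d$, and $T$ depends only on $R$ and the bits of $x$ outside $R$.

Fixing the variables of $R\setminus T$ does not change the coefficient of $x^T$, by maximality. So there is $a\in\{0,1\}^T$ such that overwriting $x_T$ by $a$ gives a point of $U$. Let $a=a(R,x)$ be the first such string. It does not change when bits of $x$ in $T$ are changed. Define
$$f_R(x)=\begin{cases}2^{|T|}\,\mathbf 1[x_T=a]&x\in U_R,\\0&\text{otherwise,}\end{cases}\qquad\qquad f=\mathbb E_Rf_R .$$

The set $U_R$ is partitioned into subcubes with free coordinates $T(R,x)$, and $f_R$ has average $1$ on each of them. Thus $f\ge0$ is supported on $U$, and $\mathbb Ef=m$.

*Step 2: expanding $f$.* For $A\subseteq[n]$, put $g_{R,A}(x)=\chi_A(a)$ if $x\in U_R$ and $A\subseteq T$, and put $g_{R,A}(x)=0$ otherwise. Let $g_A=\mathbb E_R\,g_{R,A}$. Since $2^{|T|}\mathbf 1[x_T=a]=\sum_{A\subseteq T}\chi_A(x)\chi_A(a)$, we have
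$$f=\sum_A\chi_A\,g_A .$$

The function $g_{R,A}$ vanishes identically unless $A\subseteq R$. Hence $|g_A|\le p^{|A|}$ pointwise.

Moreover, $g_{R,A}$ does not depend on $x_A$. Indeed, when $A\subseteq R$, changing $x_A$ affects neither membership in $U_R$ nor $T$. When also $A\subseteq T$, it does not affect $a$. So $g_A$ does not depend on $x_A$, and consequently
$$\hat f(S)=\sum_{A\subseteq S}\hat g_A(S\setminus A).$$

*Step 3: bounding the stability.* Let $\eta=p^{1/3}$, $c=\cosh\eta-1\ge\eta^2/2$ and $\theta=1/(1+c)$. By Cauchy–Schwarz,
$$\hat f(S)^2\le(1+c)^{|S|}\sum_{A\subseteq S}c^{-|A|}\,\hat g_A(S\setminus A)^2 .$$
Multiply by $\theta^{|S|}$ and sum over $S$. Using Parseval and then $g_A^2\le p^{|A|}\,\mathbb E_R|g_{R,A}|$, we get
$$\begin{aligned}\operatorname{Stab}_\theta(f)&\le\sum_Ac^{-|A|}\,\mathbb E[g_A^2]\le\mathbb E_{R,x}\sum_A(p/c)^{|A|}\,|g_{R,A}(x)|\\&=\mathbb E_{R,x}\Big[\mathbf 1[x\in U_R]\,(1+p/c)^{|T|}\Big]\le m\,e^{dp/c}\le m\,e^{2\eta d}.\end{aligned}$$
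Lemma 7 now gives $m^2\le e^{4\eta d}\mu(U)\,m$, which proves the theorem. ∎

## 4. Recursion on subsamples: proof of Theorem 4

Call a polynomial $P$ *admissible* if $P(0)\ne0$. For $B\subseteq[n]$, let $P_B$ be $P$ with all variables outside $B$ set to $0$. It is admissible whenever $P$ is. For admissible $P$ and $0<u\le1$, put
$$q_P(u)=\Pr_{x\sim\mu_{u/2}}[P(x)\ne0],\qquad\ell_P(u)=\ln\frac1{q_P(u)}\ge0 .$$

If $C$ is $v$-random, then $q_P(vu)=\mathbb E_C\,q_{P_C}(u)$. By Jensen's inequality,
$$\ell_P(vu)\le\mathbb E_C\,\ell_{P_C}(u).\tag{3}$$
Taking $u=1$ and using (F1) shows that $\ell_P\le(\ln2)\deg P$ everywhere.

Let $F(L)$ be the least constant such that
$$\int_{e^{-L}}^1\ell_P(u)\,\frac{du}u\le F(L)\deg P$$
for all admissible $P$, in any number of variables. Then $F$ is nondecreasing and $F(L)\le L\ln2$. Theorem 4 is the statement that $F(L)\le600$ for all $L$.

### Removing the degree seen by a subsample

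Given $B$, let $x^T$ be the first monomial of maximum degree in $P_B$. Regard $P$ as a polynomial in the variables of $B$, whose coefficients are polynomials in the other variables. Let $P^B$ be the coefficient of $x^T$.

The value $P^B(0)$ is the coefficient of $x^T$ in $P_B$. So $P^B$ is admissible, and
$$\deg P^B\le\deg P-\deg P_B.\tag{4}$$

**Lemma 8.** Let $P$ be admissible of degree at most $d$. Let $0<s<u\le1$ and $u'=(u-s)/(1-s)$. If $B$ is $s$-random, then
$$\ell_P(u)\le\mathbb E_B\,\ell_{P^B}(u')+4d\,(s/u)^{1/3}.$$

*Proof.* Choose a $u$-random set $C$ and an $(s/u)$-random subset $B\subseteq C$. Given $C$, independently choose $x$ uniform on $C$ and zero elsewhere. Then $B$ is $s$-random. Given $B$, the bits of $x$ outside $B$ have law $\mu_{u'/2}$.

If $P^B$ is nonzero at these bits, then $P_C$ is not identically zero on the subcube through $x$ with free coordinates $B$. Apply Theorem 5 to $P_C$ for each $C$, and average over $C$. This gives
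$$\mathbb E_B\,q_{P^B}(u')\le e^{4d(s/u)^{1/3}}q_P(u).$$
Take logarithms and apply Jensen's inequality. ∎

**Lemma 9.** Let $P$ be admissible of degree at most $d$. Let $L\ge0$ and $\gamma\ge1$, and let $B$ be $e^{-L-\gamma}$-random. Then
$$\int_{e^{-L}}^1\ell_P(u)\,\frac{du}u\le F(L+1)\big(\deg P-\mathbb E\deg P_B\big)+12\,d\,e^{-\gamma/3}.$$

*Proof.* Integrate Lemma 8 against $du/u$, with $s=e^{-L-\gamma}$. The error term integrates to at most $12de^{-\gamma/3}$.

For the main term, note that $du/u\le du/(u-s)=du'/u'$. Also $1\ge u'\ge u-s\ge e^{-L-1}$. So the main term is at most $F(L+1)\,\mathbb E\deg P^B$. Now use (4). ∎

### Summing over windows

Fix an admissible $P$ of degree $d\ge1$. For $z\ge0$, define
$$\phi(z)=\ell_P(e^{-z}),\qquad \Delta(z)=\mathbb E\deg P_C\quad\text{for an } e^{-z}\text{-random set } C.$$
For $z<0$, put $\phi(z)=0$ and $\Delta(z)=d$. The function $\Delta$ is nonincreasing, with values in $[0,d]$.

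Let $L>0$ and $\gamma\ge1$. For every $y\ge-L$,
$$\int_y^{y+L}\phi(z)\,dz\le F(L+1)\big(\Delta(y)-\Delta(y+L+\gamma)\big)+12\,d\,e^{-\gamma/3}.\tag{5}$$
For $y<0$, this follows from Lemma 9 with $y+L$ in place of $L$, since $F$ is nondecreasing. For $y\ge0$, apply Lemma 9 to $P_C$ for an $e^{-y}$-random $C$, average over $C$, and use (3).

Now integrate (5) over $y\in[-L,M]$, where $M>0$. Each $z\in[0,M]$ lies in $[y,y+L]$ for a set of $y$ of measure $L$. The degree terms telescope:
$$\int_{-L}^M\big(\Delta(y)-\Delta(y+L+\gamma)\big)\,dy=\int_{-L}^{\gamma}\Delta-\int_M^{M+L+\gamma}\Delta\le(L+\gamma)\,d .$$
Hence
$$L\int_0^M\phi(z)\,dz\le F(L+1)(L+\gamma)\,d+12(M+L)\,d\,e^{-\gamma/3}.$$
Since $P$ was arbitrary,
$$F(M)\le\Big(1+\frac\gamma L\Big)F(L+1)+12\Big(1+\frac ML\Big)e^{-\gamma/3}.$$

Take $L=4^i$, $\gamma=2^i$ and $M=4^{i+1}+1$. With $F_i=F(4^i+1)$, we obtain
$$F_{i+1}\le(1+2^{-i})F_i+72\,e^{-2^i/3},\qquad F_0\le2\ln2<1.4 .$$
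We have $\prod_{i\ge0}(1+2^{-i})<5$ and $\sum_{i\ge0}e^{-2^i/3}<1.6$. So $F_i\le5\,(1.4+72\cdot1.6)<600$ for every $i$. This proves Theorem 4. ∎

Since $1-q\le\ln(1/q)$, every admissible $P$ also satisfies
$$\int_0^{1/2}\Pr_{\mu_\tau}[P=0]\,\frac{d\tau}\tau\le600\deg P.\tag{6}$$

**Remark.** Extending the integral in (6) to $\tau=1$ and evaluating the beta integrals gives
$$\sum_{x:\,P(x)=0}\frac1{|x|\binom n{|x|}}\le601\deg P .$$
Up to the constant, this extends the LYM-type inequality of Clifton and Huang [CH20] from hyperplanes to hypersurfaces.

## 5. The lower bound for OR

For later use we allow a slightly wider range of errors than in Theorem 1.

**Proposition 10.** If $\ln3\le k\le2n$, then $\operatorname{pdeg}_\varepsilon(\mathrm{OR}_n)=\Omega(k\log(4n/k))$.

*Proof.* Take an $\varepsilon$-error probabilistic polynomial of degree $d$ for $1-\mathrm{OR}_n$. Necessarily $d\ge1$. Condition on $\mathbf P(0)\ne0$, an event of probability at least $2/3$. Now $\mathbf P$ is always admissible, and $\Pr[\mathbf P(x)\ne0]\le3\varepsilon/2$ for each $x\ne0$. Hence
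$$\mathbb E_{\mathbf P}\Pr_{\mu_\tau}[\mathbf P\ne0]\le\tfrac32\varepsilon+(1-\tau)^n.\tag{7}$$

Suppose $n\ge64k$. For $\tau\in[2k/n,1/2]$, the right side of (7) is at most
$$\tfrac32\varepsilon+\varepsilon^2\le\tfrac{11}6\varepsilon\le e^{-0.4k}.$$
Average Theorem 4 over $\mathbf P$ and apply Jensen's inequality. This gives
$$600\,d\ge0.4\,k\ln\frac n{4k}\ge0.2\,k\ln\frac{4n}k .$$

Suppose instead $n<64k$, so that it suffices to show $d=\Omega(k)$. By (F1) and (7) at $\tau=1/2$,
$$2^{-d}\le\tfrac32\varepsilon+2^{-n}\le4\cdot2^{-k/2}.$$
So $d\ge\max(1,k/2-2)\ge k/6$. ∎

This proves the lower bound in Theorem 1. The upper bound is due to [BHMS18], and is also the case $t=1$ of Section 6.1.

## 6. Symmetric functions: proof of Theorem 2

### 6.1 Upper bound

We first run the Alman–Williams recursion under a promise on the weight. A related recursion appears in [STV19]. We handle large weights once, outside the recursion, which avoids their extra factor of $\log n$.

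**Lemma 11.** For all reals $W,\kappa\ge1$, there is a random tuple of polynomials $(E_w)$, indexed by the integers $0\le w\le W$, with the following properties. Each $E_w$ has degree at most $100\sqrt{W\kappa}$. For each $x$ with $|x|\le W$, with probability at least $1-e^{-\kappa}$, we have $E_w(x)=\mathbf 1[|x|=w]$ for all $w$ simultaneously.

*Proof.* We induct on $\lfloor\log_2W\rfloor$, for all $\kappa$ at once. If $W\le10^4\kappa$, univariate interpolation in $|x|$ gives degree at most $W\le100\sqrt{W\kappa}$.

Otherwise, obtain $y$ from $x$ by keeping a $\frac1{16}$-random set of coordinates and zeroing the rest. Let $r=\sqrt{2W\kappa}$, so that $r\le W/16$. By Hoeffding's inequality,
$$\big||y|-|x|/16\big|\le r$$
except with probability $2e^{-4\kappa}\le e^{-\kappa}/2$. When this holds, $|y|\le W/8$.

Take an independent tuple $(E'_v)$ for the parameters $(W/8,\kappa+1)$. Let $I_{v,w}$ be a univariate polynomial of degree at most $32r$ that agrees with the indicator of $w$ on the integers of $[16v-16r,\,16v+16r]$. Set
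$$E_w(x)=\sum_{0\le v\le W/8}E'_v(y)\,I_{v,w}(|x|).$$
This tuple is correct except with probability $e^{-\kappa}/2+e^{-\kappa-1}\le e^{-\kappa}$. Its degree is at most $50\sqrt{W\kappa}+32\sqrt{2W\kappa}\le100\sqrt{W\kappa}$. ∎

Write $f(x)=c+g(x)+g'(\mathbf 1-x)$, where $c$ is a constant and $g,g'$ are real symmetric functions vanishing at all weights $\ge t$. It suffices to compute such a $g$ with error $\varepsilon/2$. Put
$$\kappa=k+2,\qquad m=\lceil3\kappa\rceil,\qquad t'=\max(t,m),\qquad W=4t'.$$
A linear combination of the polynomials in Lemma 11 gives a random polynomial $A$ of degree $O(\sqrt{tk}+k)$. For each $x$ with $|x|\le W$, it equals $g(x)$ except with probability $e^{-\kappa}$.

Next take nested random sets $S_0\supseteq S_1\supseteq\dots\supseteq S_J$, where $S_j$ is $(2^{-j}m/t')$-random and $J=\lfloor\log_2(2n/k)\rfloor$. Let $\psi$ be a univariate polynomial of degree at most $16m$ that equals $1$ on the integers of $[0,2m]$ and $0$ on those of $(2m,16m]$. Define
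$$Z(x)=\prod_{j=0}^J\psi\Big(\sum_{i\in S_j}x_i\Big).$$
The product $AZ$ has degree $O(\sqrt{tk}+k\log(2n/k))$. We check its correctness in three cases.

- **$|x|<t$.** The sum over $S_0$ has mean at most $m$, so it is at most $2m$ except with probability $e^{-m/3}$. Then all the sums are at most $2m$, and $Z(x)=1$.
- **$t\le|x|\le W$.** Here $A(x)=0=g(x)$ except with probability $e^{-\kappa}$, and the value of $Z$ is irrelevant.
- **$|x|>W$.** For some $j\le J$, the sum over $S_j$ has mean in $(4m,8m]$. It lies in $(2m,16m]$ except with probability $e^{-m/2}+e^{-8m/3}$. Then $Z(x)=0=g(x)$.

In every case the error is at most $2e^{-\kappa}\le\varepsilon/2$.

### 6.2 Lower bound

The term $\sqrt{tk}$ comes from a dimension count in the style of [Smo93, Sri23]. *Slice $w$* is the set of points of weight $w$ in $\{0,1\}^N$.

**Lemma 12.** Let $0\le j\le\min(w,N-w)$. Then:

1. Multiplication by $|x|-w$ is injective on $V_{j-1}$.
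2. The members of $V_j$ vanishing on slice $w$ are exactly those of $(|x|-w)V_{j-1}$.
3. The restriction of $V_j$ to slice $w$ has dimension $\binom Nj$.

*Proof.* Suppose $G\in V_{j-1}$ is supported on slice $w$. For $|S|=w$, the function $x^SG$ has degree less than $N$ and is supported on the single point $\mathbf 1_S$. By (F1) it is zero. Thus $G=0$, which proves part 1.

So the kernel of the restriction of $V_j$ to the slice contains $(|x|-w)V_{j-1}$, a subspace of codimension $\binom Nj$. By (F3), the image has dimension at least $\binom Nj$. Parts 2 and 3 follow. ∎

**Lemma 13.** Let $f$ be symmetric on $N=2h$ bits, with different values at weights $h$ and $h+1$. Let $b$ be an integer with $\sqrt h\le b\le h/8$. If $\varepsilon<\frac16e^{-32b^2/h}$, then $\operatorname{pdeg}_\varepsilon(f)>b$.

*Proof.* After negating $f$ if necessary, there are distinct weights $w_0,w_1,\dots,w_{2b}$ in $[h-2b,h+2b]$ such that $f$ is $1$ at weight $w_0$ and $0$ at the others.

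Suppose $\operatorname{pdeg}_\varepsilon(f)\le b$. For a polynomial $P$, let $\mathcal E$ be the set of points on slices $w_1,\dots,w_{2b}$ where $P\ne0$. Let $\mathcal E_0$ be the set of points on slice $w_0$ where $P=0$. By averaging, some $P\in V_b$ satisfies
$$|\mathcal E|+b\,|\mathcal E_0|\le3b\varepsilon\binom Nh.\tag{8}$$

Let $K_j$ be the space of members of $V_j$ that vanish on $\mathcal E$. Consider an integer $j$ with $h-4b<j\le h-3b$.

The set $\mathcal E$ misses slice $w_0$. So by Lemma 12, the restriction of $K_j$ to that slice has kernel $(|x|-w_0)K_{j-1}$. Its image therefore has dimension $\dim K_j-\dim K_{j-1}$.

For $Q\in K_j$, the product $PQ$ has degree at most $j+b\le h-2b$ and vanishes on slices $w_1,\dots,w_{2b}$. Applying Lemma 12 once for each of these slices gives
$$PQ=G\cdot\prod_{i=1}^{2b}(|x|-w_i)\qquad\text{for some }G\in V_{j-b}.$$
So on slice $w_0$ the products $PQ$ span a space of dimension at most $\binom N{j-b}$. Multiplication by $P$, acting on functions on that slice, has a kernel of dimension $|\mathcal E_0|$. Hence
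$$\dim K_j-\dim K_{j-1}\le\binom N{j-b}+|\mathcal E_0| .$$

Sum over the $b$ values of $j$. Using $\dim V_j-|\mathcal E|\le\dim K_j\le\dim V_j$ and (8), we get
$$\sum_{j=h-4b+1}^{h-3b}\left[\binom Nj-\binom N{j-b}\right]\le3b\varepsilon\binom Nh.\tag{9}$$

For these $j$ we have $\binom N{j-b}/\binom Nj\le(1-3b/h)^b\le1/2$. We also have
$$\binom Nj\Big/\binom Nh\ge\prod_{i=1}^{4b}\frac{h-4b+i}{h+i}\ge\Big(1-\frac{4b}h\Big)^{4b}\ge e^{-32b^2/h}.$$
So (9) implies $e^{-32b^2/h}\le6\varepsilon$, a contradiction. ∎

Now let $f$ and $t$ be as in Theorem 2. By minimality of $t$, after complementing the inputs if necessary, $f$ differs at weights $t-1$ and $t$. We claim that
$$\operatorname{pdeg}_\varepsilon(f)=\Omega\big(\sqrt{t\min(t,k)}\big).\tag{10}$$

Put $h=t-1$. If $h<256$, the claim holds because $\operatorname{pdeg}_\varepsilon(f)\ge1$. Otherwise, by (F2), we may assume $k\ge256$ at the cost of a constant factor. Set all but $2h$ variables to zero, and take $b=\lfloor\sqrt{h\min(h,k)}/8\rfloor$. Then $\sqrt h\le b\le h/8$ and $32b^2/h\le k/2$. So Lemma 13 applies and gives (10).

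Suppose $t>n/4$. Then $k\le n<4t$, so (10) gives $\Omega(\sqrt{tk})$. This suffices, because $k\log(2n/k)=O(\sqrt{nk})=O(\sqrt{tk})$.

Suppose $t\le n/4$. Fix $t-1$ variables to $1$ and $t$ variables to $0$. What remains is OR or its negation on more than $n/2$ variables. Proposition 10 gives the lower bound $\Omega(k\log(2n/k))$. Together with (10) this suffices, because $\sqrt{tk}\le\sqrt{t\min(t,k)}+k$. Theorem 2 is proved. ∎

## 7. Arbitrary functions: proof of Theorem 3

Let $d=\operatorname{pdeg}_{1/16}(f)\ge1$. By (F2), it suffices to prove both bounds for $d$.

**Decision tree depth.** Let $s=\operatorname{bs}(f)$. We show that $\log s=O(d)$, for which we may assume $s>2$. Introduce one variable for each sensitive block, indicating whether that block is flipped, and negate the output if necessary. This gives a function $g$ on $s$ bits with $g(0)=0$ and $g(e_i)=1$ for all $i$. It has a $\frac1{16}$-error probabilistic polynomial $\mathbf P$ of degree at most $d$.

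Let $\tau\in[1/s,1/2]$ and $x\sim\mu_\tau$. Let $x'$ be $x$ with a uniformly random coordinate $i$ set to $1$. The law of $x'$ has density $z\mapsto|z|/(s\tau)$ with respect to $\mu_\tau$. By Cauchy–Schwarz, the laws of $x$ and $x'$ are within total variation distance $1/(2\sqrt{s\tau})\le1/2$. Hence
$$\Pr[g(x)=1]+\Pr[g(x')=0]\ge\tfrac12 .$$
Allowing for errors of $\mathbf P$ at the four points $0,x,e_i,x'$, we obtain
$$\Pr[\mathbf P(0)=0,\ \mathbf P(x)=1]+\Pr[\mathbf P(e_i)=1,\ \mathbf P(x')=0]\ge\tfrac14 .$$

Fix $P$ and $i$. In the first event, $x$ is a zero of the admissible polynomial $1-P$. In the second, $x$ is a zero of the admissible polynomial $P|_{x_i=1}$. Integrating against $d\tau/\tau$ and using (6) gives $\frac14\ln(s/2)\le1200\,d$. By (F4),
$$\log D(f)=O(d).\tag{11}$$

**Number of variables.** Suppose $f$ depends on all $n$ of its variables, and let $D=D(f)$. For each $i$, run an optimal decision tree on two inputs that differ only at $i$ and have different values. The queried variables other than $i$ form a set $C_i$ of size at most $2D$. Under the common assignment $\alpha_i$ that the two inputs give to $C_i$, the function $f$ becomes $x_i$ or $1-x_i$.

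Declare each variable *free* independently with probability $1/(4D)$. Give each other variable an independent uniform label in $[r]$, where $r=4D^2$. Call $i$ *good* if it is free and the variables of $C_i$ are all labelled, with distinct labels. This has probability at least $\frac1{4D}\cdot\frac12\cdot\frac12$. Fix an outcome with $M\ge n/(16D)$ good variables.

Replace every variable with label $j$ by a new variable $y_j$. For each good $i$, choose $a_i\in\{0,1\}^r$ that induces $\alpha_i$. For any $v\in\{0,1\}^M$, some setting of the free variables gives a function of $y$ whose value at each $a_i$ is $v_i$. By averaging, some polynomial in $y$ of degree at most $d$ takes the value $v_i$ at $a_i$ for all but at most $M/16$ good indices $i$.

The vectors $(Q(a_i))_i$ with $\deg Q\le d$ form a space of dimension $\Lambda\le(r+1)^d$. Any coordinate projection of this space contains at most $2^\Lambda$ Boolean vectors, because its members are determined by at most $\Lambda$ coordinates. Counting the vectors $v$ gives
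$$2^M\le\binom M{\lfloor M/16\rfloor}2^{M/16}\,2^\Lambda\le2^{M/2+\Lambda}.$$
Thus $n\le16DM\le32D(4D^2+1)^d$. By (11), $\log n=O(d^2)$. ∎

With the construction of [SV21], the least probabilistic degree of a Boolean function depending on $n$ variables is therefore $\Theta(\sqrt{\log n})$.
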